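\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\begin{document}

\title{The rate of convergence of K\"ahler-Ricci flow\\ on minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, on a compact K\"ahler manifold with semi-ample canonical bundle, the distance functions of the normalized K\"ahler-Ricci flow converge uniformly to that of the canonical model, with an error of at most $e^{-t/2}$ times a power of $t$. The same bound follows for the Gromov-Hausdorff distance. The exponent $\frac12$ for the distance functions is optimal on every such manifold whose canonical bundle is not ample.
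\end{abstract}

\section{Introduction}

This paper determines the exponential rate at which the K\"ahler-Ricci flow approaches the canonical model.

\begin{theo}\label{main}
Let $M$ be a compact K\"ahler manifold of dimension $n$ and Kodaira dimension $\kappa$, with $K_M$ semi-ample. Let $d_t$ be the distance function of a solution $\omega(t)$ to
\begin{equation}\label{KRF}
\frac{\partial}{\partial t}\omega=-\Ric-\omega,\qquad\omega(0)=\omega_0,
\end{equation}
let $\pi:M\to(M_{can},d_\infty)$ be the map onto the canonical model, and put
$$\delta(t)=\sup_{x,x'\in M}\big|d_t(x,x')-d_\infty(\pi(x),\pi(x'))\big|.$$
There is a constant $C=C(M,\omega_0)$ such that, for all $t\ge0$,
\begin{equation}\label{upper}
\delta(t)\le\begin{cases}C(1+t)^{3/2}\,e^{-t/2},&\kappa=n,\\ C(1+t)^{9/2}\,e^{-t/2},&\kappa<n.\end{cases}
\end{equation}
If $K_M$ is not ample, then $\delta(t)\ge C^{-1}e^{-t/2}$ for all large $t$.
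\end{theo}

The distance $d_\infty$ comes from the singular K\"ahler-Einstein metric when $\kappa=n$, and from the twisted K\"ahler-Einstein metric of Song-Tian \cite{ST12} when $0<\kappa<n$. For $\kappa=0$ the canonical model is a point. The Gromov-Hausdorff distance between $(M,d_t)$ and $(M_{can},d_\infty)$ is at most $\delta(t)$. Every smooth minimal model of general type satisfies the hypothesis, and the abundance conjecture predicts that it holds whenever the flow exists for all time.

For minimal models of general type, Gromov-Hausdorff convergence was proved by Tian-Zhang \cite{TZ15} for $n\le3$, by Guo-Song-Weinkove \cite{GSW} for $n=2$, and by Wang \cite{Wa} in all dimensions. After work on collapsing cases in \cite{STZ,LT21}, Lee-Tosatti-Zhang \cite{LTZ} proved it for all semi-ample $K_M$, and Fong-Liu \cite{FL} gave a second proof. These convergence theorems are qualitative. When $\pi$ is a submersion, Fong-Zhang \cite{FZ} showed that the fibers shrink like $e^{-t/2}$. To our knowledge no global rate was known in the presence of singular fibers or an exceptional locus. Our proof builds on \cite{LTZ}, from which we take, in particular, the H\"older continuity of the limit potential and the identification of the limit space.

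We do not determine the best power of $t$ in (\ref{upper}). Some unbounded factor is necessary in general: $e^{t/2}\delta(t)\to\infty$ on a minimal elliptic surface with $\kappa=1$ and nonconstant $j$-invariant. When $\kappa<n$, the lower bound also holds for the Gromov-Hausdorff distance itself. Both facts are proved in Section 3.4.

The upper bound rests on two estimates. The first says that, along a K\"ahler-Ricci flow, a perturbation of size $\eta$ in the potential lengthens distances by at most about $\sqrt\eta$, up to a logarithm. The second says that the potentials of (\ref{KRF}) converge like $e^{-t}$, up to a power of $t$, uniformly across the singular fibers.

Section 2 contains the first estimate. In Section 3 we bound the geometry of the Ricci-flat fibers, prove the second estimate, and deduce Theorem \ref{main}.

\section{A distance estimate under K\"ahler-Ricci flow}

Li \cite{Li17} observed that the modulus of continuity of a K\"ahler potential controls the distance function. Guo-Song-Sturm \cite{GSS} proved a qualitative one-sided stability of distances under a lower Ricci bound. We need a quantitative statement without such a bound. It takes the form of a space-time gradient estimate, in the spirit of Bakry-Ledoux \cite{BL} and Kuwada \cite{Ku}. As in \cite{FL}, distances are compared by way of Lipschitz functions.

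Throughout the paper $\nabla$, $\triangle$ and $|\cdot|$ are Riemannian. For a real $(1,1)$-form $\beta$ and a real vector $v$ we write $\beta[v]=\beta(v,Jv)$. Thus $\omega[v]=|v|^2$ and
\begin{equation}\label{hess}
(\ddb\psi)[v]=\tfrac12\big(\nabla^2\psi(v,v)+\nabla^2\psi(Jv,Jv)\big).
\end{equation}

Let $g(s)$, $-4\tau_1\le s\le0$, be a K\"ahler solution of $\partial_sg=-2\Ric$ on a compact manifold $M$ of complex dimension $n$. We use the backward time $\tau=-s$ and write $g_\tau$, $\omega_\tau$ for the metric at time $-\tau$. Let $\nu_{z,\tau}$ be the conjugate heat kernel measure based at $(z,0)$. For a function $h$ on $M$ put $P_\tau h(z)=\int h\,d\nu_{z,\tau}$. This is the value at time $0$ of the solution to the heat equation which equals $h$ at time $-\tau$. Define
\begin{equation}\label{defH}
H(z,\tau)=\int_1^2w(\theta)P_{\theta\tau}h(z)\,d\theta,\qquad w(\theta)=2(2-\theta).
\end{equation}
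In this section $C$ depends only on $n$.

\begin{theo}\label{key}
Let $0<\tau_0<\tau_1$, $0<\eta\le\tau_1$, $h\in W^{1,2}(M)$, and let $E\subset M$ be a Borel set. Assume that for every $\tau\in[\tau_0,2\tau_1]$:
\begin{itemize}
\item[{\rm(a)}] there is a smooth function $\psi$ with $|\psi|\le\eta$ such that $\sigma=\omega_\tau+\ddb\psi\ge0$ on $M$, and $dh(v)^2\le\sigma[v]$ for all $v$ at almost every point of $M\backslash E$;
\item[{\rm(b)}] $\big(\int_E|dh|_{g_\tau}^{4/3}d\nu_{z,\tau}\big)^{3/4}\le\eta/\tau_1$ for all $z\in M$.
\end{itemize}
Then, on $M\times[\tau_0,\tau_1]$,
\begin{equation}\label{grad}
|\nabla H|_{g_0}+\sqrt\eta\,|\partial_\tau H|\le1+\frac{C\eta}{\tau}.
\end{equation}
Consequently, if $d=d_{g_0}(x,x')$ satisfies $\tau_0+\sqrt\eta\,d\le\tau_1$, then
\begin{equation}\label{dist}
|H(x,\tau_0)-H(x',\tau_0)|\le d+C\sqrt\eta\,\log\frac{\tau_1}{\tau_0}.
\end{equation}
\end{theo}

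Fix a probability measure $\nu_0$ with smooth positive density, and let
$$\nu=\nu_\tau=\int\nu_{z,\tau}\,d\nu_0(z),\qquad d\nu=e^{-b}dv_{g_\tau},$$
be the corresponding solution to the conjugate heat equation. We write $\|\cdot\|$ for the norm of $L^2(\nu_\tau)$. For smooth $\phi$,
\begin{equation}\label{evol}
\frac d{d\tau}\int\phi\,d\nu=\int(\partial_\tau\phi+\triangle\phi)\,d\nu,\qquad\int\triangle\phi\,d\nu=\int d\phi(\nabla b)\,d\nu.
\end{equation}
The first lemma is a known consequence of Perelman's formula \cite{Pe}; cf. \cite{Ba}.

\begin{lemm}\label{fisher}
We have $\|\nabla b\|^2\le C/\tau$ for $0<\tau\le2\tau_1$, and
$$\int_\tau^{2\tau}\Big(\|\nabla^2b\|^2+\int|\nabla b|^4d\nu\Big)\le\frac C\tau,\qquad0<\tau\le\tau_1.$$
\end{lemm}
\begin{proof}
The maximum principle gives $R\ge-n/(2\tau_1)$ for $\tau\le2\tau_1$. The functional $\mathcal F=\int(|\nabla b|^2+R)d\nu=\int(\triangle b+R)d\nu$ satisfies
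$$\frac{d\mathcal F}{d\tau}=-2\|\Ric+\nabla^2b\|^2\le-\frac1n\mathcal F^2.$$
Hence $-n/\tau\le\int R\,d\nu\le\mathcal F\le n/\tau$, which gives the first bound. We also have $\frac d{d\tau}\int R\,d\nu=-2\|\Ric\|^2$. Integrating both evolution equations over $[\tau,2\tau]$ bounds $\int_\tau^{2\tau}\|\nabla^2b\|^2$. Finally,
$$\int|\nabla b|^4d\nu=\int\Div(|\nabla b|^2\nabla b)\,d\nu\le C\int|\nabla b|^2|\nabla^2b|\,d\nu,$$
so $\int|\nabla b|^4d\nu\le C\|\nabla^2b\|^2$.
\end{proof}

Suppose that $h$ is $L$-Lipschitz for every $g_\tau$. Then (\ref{evol}) and Lemma \ref{fisher} give $|\frac d{d\tau}\int h\,d\nu|\le CL\tau^{-1/2}$. Letting $\nu_0$ tend to a Dirac mass, we get
\begin{equation}\label{endpoint}
|H(z,\tau)-h(z)|\le CL\sqrt\tau.
\end{equation}

\begin{lemm}\label{parts}
If $|\psi|\le\eta$ and $\omega_\tau+\ddb\psi\ge0$, then for every smooth vector field $W$,
$$\int(\ddb\psi)[W]\,d\nu\le C\sqrt\eta\,\|W\|\,\|\nabla W\|+C\eta\Big(\|\nabla W\|^2+\int|W|^2\big(|\nabla b|^2+|\nabla^2b|\big)d\nu\Big).$$
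\end{lemm}
\begin{proof}
Since $J$ is parallel, by (\ref{hess}) it suffices to bound $\int\nabla^2\psi(W,W)d\nu$. Integration by parts gives
\begin{align*}
\int\nabla^2\psi(W,W)\,d\nu&=-\int\big(W\psi\cdot\Div W+(\nabla_WW)\psi\big)d\nu+\int W\psi\cdot Wb\,d\nu,\\
\int W\psi\cdot Wb\,d\nu&=-\int\psi\big(\nabla^2b(W,W)+(\nabla_WW)b+Wb\cdot\Div W-(Wb)^2\big)d\nu.
\end{align*}
The second line satisfies the stated bound. The remaining integral in the first line is at most $C\big\||W||\nabla\psi|\big\|\,\|\nabla W\|$. Multiply $-\triangle\psi\le2n$ by $(\psi+\eta)|W|^2$ and integrate by parts to get
$$\int|W|^2|\nabla\psi|^2d\nu\le4n\eta\|W\|^2+2\eta\int|W||\nabla\psi|\big(2|\nabla W|+|W||\nabla b|\big)d\nu.$$
Thus
$$\big\||W||\nabla\psi|\big\|\le C\sqrt\eta\,\|W\|+C\eta\big(\|\nabla W\|+\big\||W||\nabla b|\big\|\big),$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
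Let $V_0$ be a smooth vector field with $|V_0|_{g_0}\le1$. Solve, with initial value $V_0$, the linear equation
$$\partial_\tau V=\triangle V-2\nabla_{\nabla b}V-\Ric(V).$$
Since $\partial_\tau g=2\Ric$, we have $\partial_\tau|V|^2=\triangle|V|^2-2\langle\nabla b,\nabla|V|^2\rangle-2|\nabla V|^2$. The maximum principle and (\ref{evol}) give
\begin{equation}\label{diss}
|V|\le1,\qquad\frac d{d\tau}\|V\|^2=-2\|\nabla V\|^2.
\end{equation}
If $\alpha$ is the differential of a solution to the heat equation, then $\partial_\tau\alpha=-\triangle\alpha+\Ric(\alpha)$. By (\ref{evol}) and an integration by parts,
$$\frac d{d\tau}\int\alpha(V)\,d\nu=\int\alpha\big(\partial_\tau V-\triangle V+2\nabla_{\nabla b}V+\Ric(V)\big)d\nu=0.$$
Therefore
$$\int d(P_\tau h)(V_0)\,d\nu_0=\int dh(V)\,d\nu_\tau,\qquad\int\partial_\tau P_\tau h\,d\nu_0=\int dh(\nabla b)\,d\nu_\tau.$$
These identities extend from smooth $h$ to $h\in W^{1,2}$ by density.

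Fix $\tau\in[\tau_0,\tau_1]$, put $q=\eta/\tau$, and let $c=\pm\sqrt\eta$. For a quantity $\phi$ depending on time, write $\mathbb E\,\phi=\int_1^2w(\theta)\phi(\theta\tau)d\theta$. At backward time $\theta\tau$ put $W=V+c\theta\nabla b$. Then
\begin{equation}\label{dual}
\int\big(dH(V_0)+c\,\partial_\tau H\big)d\nu_0=\mathbb E\int dh(W)\,d\nu.
\end{equation}

Let $\mathcal D=\tau\int_1^2w(\theta)^2\|\nabla V\|^2(\theta\tau)\,d\theta$. Since $\int_\theta^2w=w(\theta)^2/4$, we obtain from (\ref{diss})
$$\mathbb E\|V\|^2\le1-\frac{\mathcal D}2,\qquad\mathbb E\|\nabla V\|\le\sqrt{\mathcal D/\tau},\qquad\mathbb E\|\nabla V\|^2\le\frac1\tau.$$
We combine these with Lemma \ref{fisher}, the bound $|V|\le1$, and the identity $\int\langle V,\nabla b\rangle d\nu=\int\Div V\,d\nu$. This gives $\|W\|\le1+C\sqrt q$ and
\begin{align*}
\mathbb E\|W\|^2&\le1-\frac{\mathcal D}2+C\sqrt{q\mathcal D}+Cq,\\
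\sqrt\eta\;\mathbb E\big(\|W\|\,\|\nabla W\|\big)&\le C(1+\sqrt q)\big(\sqrt{q\mathcal D}+q\big),\\
\eta\,\mathbb E\Big(\|\nabla W\|^2+\int|W|^2\big(|\nabla b|^2+|\nabla^2b|\big)d\nu\Big)&\le C(q+q^2).
\end{align*}
By (a) and Lemma \ref{parts},
$$\mathbb E\int_{M\backslash E}dh(W)^2d\nu\le1-\frac{\mathcal D}2+C(\sqrt q+q)\sqrt{\mathcal D}+C(q+q^2)\le(1+Cq)^2.$$
By (b), H\"older's inequality and Lemma \ref{fisher},
$$\mathbb E\int_E|dh(W)|\,d\nu\le\frac\eta{\tau_1}\,\mathbb E\|W\|_{L^4(\nu)}\le\frac{C\eta}{\tau_1}(1+\sqrt q)\le Cq,$$
because $\eta/\tau_1\le\min(1,q)$. So (\ref{dual}) is at most $1+Cq$. Letting $\nu_0$ tend to a Dirac mass and choosing $V_0$ and the sign of $c$ suitably, we get (\ref{grad}).

For (\ref{dist}), let $\gamma:[0,d]\to M$ be a unit speed minimal $g_0$-geodesic from $x$ to $x'$. Integrate (\ref{grad}) along the path $(\gamma(l),\tau(l))$, where $\tau(l)=\tau_0+\sqrt\eta\min(l,d-l)$, and use $\int_0^d\eta\,\tau(l)^{-1}dl\le2\sqrt\eta\log(\tau_1/\tau_0)$.
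\end{proof}

\section{K\"ahler-Ricci flow with semi-ample canonical bundle}

\subsection{Estimates on the Calabi-Yau fibers}

If $\kappa=0$, then $e^t\omega(t)$ converges smoothly to a Ricci-flat metric \cite{Cao}, and Theorem \ref{main} follows. So let $\kappa\ge1$. From now on, positive constants $C,c$ depend only on $(M,\omega_0)$. Put
$$k=n-\kappa,\qquad N=1\ \mbox{ if }k=0,\qquad N=3\ \mbox{ if }k\ge1.$$

Write $Y=M_{can}$, embedded in a projective space so that $\pi^*\mathcal O(1)=K_M^m$. Let $Y^\circ$ be the set of smooth points of $Y$ which are regular values of $\pi$, and put $M^\circ=\pi^{-1}(Y^\circ)$ and $M_y=\pi^{-1}(y)$. Functions and forms on $Y$ are identified with their pull-backs to $M$.

Choose a finite linear projection $Y\to\mathbb CP^\kappa$, and let $p:M\to\mathbb CP^\kappa$ be its composition with $\pi$. Choose a hypersurface $Z\subset\mathbb CP^\kappa$ whose complement has preimage $Y'\subset Y^\circ$, with $Y'$ unramified over $\mathbb CP^\kappa\backslash Z$. Put $M'=\pi^{-1}(Y')$ and $\chi=\frac1mp^*\omega_{FS}$, and let $\Omega$ be a smooth volume form with $\ddb\log\Omega=\chi$. Then
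$$\omega(t)=\hat\omega_t+\ddb\varphi,\qquad\hat\omega_t=(1-e^{-t})\chi+e^{-t}\omega_0,$$
where
\begin{equation}\label{MA}
\dot\varphi+\varphi=\log\frac{e^{kt}\omega(t)^n}{\Omega},\qquad\varphi(0)=0.
\end{equation}

For $y\in Y^\circ$ let $\omega_y$ be the Ricci-flat metric in $[\omega_0|_{M_y}]$. Put $V_F=\int_{M_y}\omega_y^k$ and $\mu_y=\omega_y^k/V_F$. Let $\omega_{SF}=\omega_0+\ddb\rho$ be the form on $M^\circ$ which restricts to $\omega_y$ on each fiber. We normalize $\rho$ by $\sum_{i=0}^k\int_{M_y}\rho\,\omega_{SF}^i\wedge\omega_0^{k-i}=0$. Then $\rho$ vanishes somewhere on each fiber, and
$$T:=V_F^{-1}\pi_*\omega_0^{k+1}=V_F^{-1}\pi_*\omega_{SF}^{k+1}\ge0.$$
If $k=0$, then $V_F=1$ and $\rho=0$. We use the following known results.

\begin{theo}\label{known}
\begin{itemize}
\item[{\rm(1)}] {\rm\cite{ST16}} With $u=\varphi+\dot\varphi$, we have $\Ric=-\chi-\ddb u$ and
$$|\varphi|+|\dot\varphi|+|\nabla u|+|R|+\tr_{\omega(t)}\chi\le C.$$
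\item[{\rm(2)}] {\rm\cite{ST12}, \cite[Theorem 3.1]{LTZ}} The canonical metric $\omega_\infty=\chi+\ddb\varphi_\infty$ is a smooth K\"ahler metric on $Y^\circ$ with
$$\tbinom nk\,\omega_\infty^\kappa\wedge\omega_{SF}^k=e^{\varphi_\infty}\Omega.$$
The function $\varphi_\infty$ is H\"older continuous on $(M,\omega_0)$.
\item[{\rm(3)}] {\rm\cite{Ts,TZ06,TWY}} $|\omega(t)-\omega_\infty-e^{-t}\omega_{SF}|_{\omega(t)}\to0$ locally uniformly on $M^\circ$.
\item[{\rm(4)}] {\rm\cite{So}, \cite[Theorem 15]{Sz}, \cite[Theorem 1.2]{LTZ}} The metric completion of $(Y^\circ,\omega_\infty)$ is naturally homeomorphic to $Y$; we denote it by $(Y,d_\infty)$. It is a noncollapsed ${\rm RCD}(-1,2\kappa)$ space, and it is the Gromov-Hausdorff limit of $(M,d_t)$. In particular, $\diam(M,d_t)\le C$.
\end{itemize}
\end{theo}

The references use $\frac1m\pi^*\omega_{FS}$ in place of $\chi$. The two forms differ by $\ddb$ of a function which is smooth near $Y$ in the projective space, and this affects none of the statements.

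Let $\beta$ be a real $(1,1)$-form on $M'$ which is positive on the fibers. For $\xi\in T_yY'$, let $\xi^\beta$ be its lift which is $\beta$-orthogonal to $M_y$. Splitting $\beta$ into horizontal and vertical parts gives, for any real $(1,1)$-form $\sigma$,
\begin{equation}\label{push}
\pi_*(\sigma\wedge\beta^k)[\xi]=\int_{M_y}\Big(\sigma[\xi^\beta]+\beta[\xi^\beta]\,\tr_{\beta|_{M_y}}\big(\sigma|_{M_y}\big)\Big)\beta^k.
\end{equation}
Write $\xi^{SF}$ for the lift defined by $\omega_{SF}$, and put $c_\xi=\omega_{SF}[\xi^{SF}]$. By (\ref{push}),
$$\int c_\xi\,d\mu_y=\frac{T[\xi]}{k+1}\ge0.$$

The Weil-Petersson form is $\omega_{WP}=\ddb\log\det(g_{\alpha\bar\beta})$, where $g_{\alpha\bar\beta}$ is the matrix of $\omega_y$ in local fiber coordinates. Put $F=\pi_*\Omega/\chi^\kappa$. Then $\chi^\kappa\wedge\omega_{SF}^k=V_F\Omega/F$, and $\Ric(\chi)$ is a constant multiple of $\chi$ on $Y'$. Hence
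\begin{equation}\label{WP}
\omega_{WP}=A_0\chi-\ddb\log F
\end{equation}
for a constant $A_0$. We also have, as in \cite{Sch,BCS},
\begin{equation}\label{geod}
\tfrac12\triangle_{\omega_y}c_\xi\le\omega_{WP}[\xi].
\end{equation}
To see this, restrict to a disc with coordinate $y$ and let $\phi$ be a local potential of $\omega_{SF}$. At a given point choose fiber coordinates with $\phi_{y\bar\beta}=0$ and $g_{\alpha\bar\beta}=\delta_{\alpha\beta}$. Differentiating there gives
$$(\log\det g)_{y\bar y}=\sum_\gamma\big(\phi_{y\bar y}-\phi_{y\bar\beta}g^{\bar\beta\alpha}\phi_{\alpha\bar y}\big)_{\gamma\bar\gamma}+\sum_{\alpha,\beta}|\phi_{y\bar\alpha\bar\beta}|^2,$$
which implies (\ref{geod}). Integrating (\ref{geod}) over $M_y$ shows that $\omega_{WP}\ge0$.

We measure the degeneration of the fibers by a single function. Let $s_Z$ be a section defining $Z$, with $|s_Z|\le1$.

\begin{lemm}\label{weight}
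There are a smooth function $\ell\ge1-\log|s_Z|^2$ on $Y'$ and constants $A\ge1$, $\gamma>0$ such that
$$\Theta:=A\chi-\ddb\ell\ge T+\omega_{WP},\qquad\int_Me^{2\gamma\ell}\,\Omega<\infty.$$
\end{lemm}
\begin{proof}
The current $V_F^{-1}p_*\omega_0^{k+1}$ on $\mathbb CP^\kappa$ is closed and positive. So it equals $a_0\omega_{FS}+\ddb\Psi$ for some $\Psi\le0$ which is smooth off $Z$. Its pull-back to $Y'$ dominates $T$. Since $\chi^\kappa\wedge\omega_0^k\le C\Omega$, we have $F\ge c$. Put
$$\ell=C-\log|s_Z|^2+\log F-\Psi.$$
The inequality for $\Theta$ follows from (\ref{WP}). The function $-\ell$ is bounded above, so it extends to an $A\chi$-plurisubharmonic function on $M$. Skoda's integrability theorem gives $\gamma$.
\end{proof}

Suppose $k\ge1$. The minors of $dp$ have no common zero outside $p^{-1}(Z)$. So the Nullstellensatz gives
$$\frac{\chi^\kappa\wedge\omega_0^k}{\Omega}\ge c|s_Z|^C\ge e^{-C\ell}.$$
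The left side is a smooth function on $M$, and on $M_y$ it is proportional to $\omega_0^k/\mu_y$. By the implicit function theorem there is a radius $r_y=e^{-C\ell(y)}$ with two properties. First, $(M_y,r_y^{-2}\omega_0)$ has uniformly bounded curvature and injectivity radius at least $2$. Second, $\mu_y/\omega_0^k$ varies by a factor of at most $2$ on each ball of radius $r_y$. We write $D(x,r)$ for the geodesic balls of $(M_y,\omega_0)$.

\begin{lemm}\label{osc}
Let $k\ge1$, $y\in Y'$ and $0<r\le r_y$. Let $\sigma\ge0$ be a smooth closed $(1,1)$-form on $M_y$ with $\int\sigma\wedge\omega_0^{k-1}\le a^2$, and let $h$ be a Lipschitz function on $M_y$ with $dh(v)^2\le\sigma[v]$. Then there is a constant $h_0$ such that
$$\fint_{D(x,r)}|h-h_0|\,\omega_0^k\le Ca|\log r|\quad\forall x\in M_y,\qquad\int_{M_y}|h-h_0|\,d\mu_y\le Ca|\log r|.$$
\end{lemm}
\begin{proof}
We may take $a=1$. Fix $x\in M_y$, and use a holomorphic chart of $M$ of uniform size $r_*$ centered at $x$. Let $S_s$ be the part of $M_y$ in the coordinate ball of radius $s$, equipped with the Euclidean metric. Lelong's monotonicity formula for the closed positive currents $[M_y]$ and $\sigma\wedge[M_y]$ gives
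\begin{equation}\label{lelong}
\vol(S_s)\le Cs^{2k},\qquad\int_{S_s}|\nabla h|^2\le Cs^{2k-2},\qquad s\le r_*.
\end{equation}
Let $h_r(x)$ be the mean of $h$ on $D(x,r)$. Since $D(x,r)\subset S_{Cr}$, the Poincar\'e inequality gives $\fint_{D(x,r)}|h-h_r(x)|\le C$.

Put $L=C_*|\log r|$ and $\zeta=(1-|h-h_r(x)|/L)_+$. If $C_*$ is large, then $(Cr)^{-2k}\int_{S_{Cr}}\zeta\ge c$. As $S_s$ is minimal, we can apply the divergence theorem to $\zeta$ times the position vector, as in \cite{MS}. With (\ref{lelong}) this gives
$$\frac d{ds}\Big(s^{-2k}\int_{S_s}\zeta\Big)\ge-s^{-2k}\int_{S_s}|\nabla\zeta|\ge-\frac C{Ls}.$$
Integrate from $Cr$ to $r_*$. For large $C_*$ we find that $\{|h-h_r(x)|<L\}$ has volume at least a uniform $c>0$.

The total volume of $M_y$ is fixed, so $h_r$ takes at most $C$ values which are pairwise $2L$ apart. The range of $h_r$ is an interval, since $M_y$ is connected. Its length is therefore at most $CL$, which proves the first estimate. The second follows by covering $M_y$ by balls $D(x_i,r)$ with bounded overlap.
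\end{proof}

For polarized one-parameter degenerations, sharper forms of the first two bounds below are due to Li-Tosatti \cite{LT20} and Li \cite{Li24}. The use of the Green function in the third is from Braun-Choi-Schumacher \cite{BCS}.

\begin{lemm}\label{fiber}
Let $k\ge1$ and $y\in Y'$. Along $M_y$ we have
$$\diam(M_y,\omega_y)\le C\ell,\qquad|\rho|\le C\ell^2,\qquad\omega_{SF}+C\ell^2\omega_{WP}\ge0.$$
Moreover,
\begin{equation}\label{green}
\triangle_{\omega_y}\phi\ge-1\quad\Longrightarrow\quad\phi\le\int_{M_y}\phi\,d\mu_y+C\ell^2.
\end{equation}
\end{lemm}
\begin{proof}
Let $x_0,x_1$ realize the diameter $D$ of $\omega_y$. Apply Lemma \ref{osc} to $h=d_{\omega_y}(x_0,\cdot)$, with $\sigma=\omega_y$ and $r=r_y$. By Bishop-Gromov comparison, the $\omega_y$-balls of radius $D/4$ about $x_0$ and $x_1$ have $\mu_y$-measure at least $4^{-2k}$. On one of them $|h-h_0|\ge D/4$. Hence $D\le C\ell$.

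When $\Ric\ge0$, the Green function with mean zero for the normalized volume is at least $-C(k)D^2$; see \cite[Theorem 3.2]{BM}. This gives (\ref{green}). By (\ref{geod}) and (\ref{green}) we have $c_\xi\ge-C\ell^2\omega_{WP}[\xi]$, which is the third bound.

Let $O$ be the oscillation of $\rho$ on $M_y$. On $M_y$ the form
$$\sigma=2O\omega_0+\ddb(\rho-\inf\rho)^2\ge2\sqrt{-1}\partial\rho\wedge\bar\partial\rho$$
satisfies $d\rho(v)^2\le\sigma[v]$. Apply Lemma \ref{osc} to $\rho$, with $a^2=2OV_F$ and $r=r_y$. Since $\triangle_{\omega_0|_{M_y}}\rho\ge-2k$, the mean value inequality on $D(x,r_y)$ then gives
$$\sup\rho\le h_0+C\ell\sqrt O+C\le\int\rho\,d\mu_y+C\ell\sqrt O+C.$$
Since $\triangle_{\omega_y}\rho\le2k$, (\ref{green}) gives $\int\rho\,d\mu_y\le\inf\rho+C\ell^2$. Thus $O\le C\ell^2$. Finally, $|\rho|\le O$ because $\rho$ has a zero on $M_y$.
\end{proof}

\subsection{Decay of the K\"ahler potential}

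\begin{theo}\label{potential}
For all $t\ge0$,
$$\|\varphi(t)-\varphi_\infty\|_{C^0(M)}\le C(1+t)^Ne^{-t}.$$
\end{theo}
\begin{proof}
Fix $t_1>0$ and work on $[0,t_1]$. Put
$$\epsilon=e^{-t},\qquad Q=\max_{t\le t_1}e^t\|\varphi-\varphi_\infty\|_{C^0},\qquad\Lambda=C_2(1+t_1),$$
with $C_2$ to be chosen large. Until $C_2$ is fixed, the constants $C$ do not depend on it. Let $K=C\Lambda^2$ if $k\ge1$, and $K=1$ if $k=0$. By Lemma \ref{fiber}, over the compact set $\{\ell\le\Lambda\}$ we have $|\rho|\le K$ and $\omega_{SF}+K\omega_{WP}\ge0$, and every $\omega_y$-plurisubharmonic function exceeds its $\mu_y$-mean by at most $K$. Put
$$a=(k+1)K+Q/\Lambda,\qquad B=1+Aa,\qquad f(t)=C_1B(1+t)\epsilon,$$
where $C_1$ is a large uniform constant. Note that $\dot f+f=C_1B\epsilon$.

\medskip\noindent{\it Step 1: a lower barrier on $\{\ell\le\Lambda\}$.} For $t\ge t_0=\log2B$ let
$$\varphi_-=(1-B\epsilon)\varphi_\infty+\epsilon(\rho-a\ell)-f.$$
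Then
$$\omega_-:=\hat\omega_t+\ddb\varphi_-=(1-B\epsilon)\omega_\infty+\epsilon(\omega_{SF}+a\Theta),$$
and both terms on the right are semi-positive. Keeping one term of the binomial expansion of $\omega_-^n$, we get
$$\log\frac{e^{kt}\omega_-^n}{\Omega}\ge\varphi_\infty+\kappa\log(1-B\epsilon)\ge\varphi_\infty-C_1B\epsilon=\dot\varphi_-+\varphi_-.$$
At $t=t_0$ we have $\varphi_-\le\varphi$, because $|\varphi|\le C$ and $f(t_0)\ge C_1/2$. The same inequality holds on $\{\ell=\Lambda\}$, because $a\Lambda\ge Q$. By the maximum principle, $\varphi_-\le\varphi$ on $\{\ell\le\Lambda\}$. Hence
\begin{equation}\label{lowerbar}
e^t(\varphi_\infty-\varphi)\le a\ell+CB(1+t)\quad\mbox{on }\{\ell\le\Lambda\}.
\end{equation}
For $t\le t_0$ this is trivial, since $e^t\le2B$.

\medskip\noindent{\it Step 2: an upper barrier on $\{\ell\le\Lambda\}$.} Consider the function $\bar\varphi=\int_{M_y}(\varphi-\epsilon\rho)d\mu_y$ on $Y'$. Since $\omega_{SF}$ is closed,
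$$V_F^{-1}\pi_*\big(\omega(t)\wedge\omega_{SF}^k\big)=(1-\epsilon)\chi+\epsilon T+\ddb\bar\varphi.$$
Each point of $M_y$ defines a positive form $\omega_H$ on $T_yY'$ by $\omega_H[\xi]=\omega(t)[\xi^{SF}]$. We have $c_\xi\ge-K\omega_{WP}[\xi]$ and $\int\tr_{\omega_y}\omega(t)\,d\mu_y=k\epsilon$. So (\ref{push}) gives
$$\int_{M_y}\omega_H\,d\mu_y\le\bar\omega:=(1-\epsilon)\chi+\epsilon(T+kK\omega_{WP})+\ddb\bar\varphi.$$
The determinant of a positive block matrix is at most the product of the determinants of its diagonal blocks. Thus (\ref{MA}) and Theorem \ref{known} (2) give
$$\dot\varphi+\varphi\le\varphi_\infty+\log\frac{\omega_H^\kappa}{\omega_\infty^\kappa}+\log\frac{(e^t\omega(t)|_{M_y})^k}{\omega_y^k}.$$
Average with respect to $\mu_y$. The last term has nonpositive mean by Jensen's inequality, and $\log\det$ is concave. Therefore
\begin{equation}\label{subsol}
\partial_t\bar\varphi+\bar\varphi\le\varphi_\infty+\log\frac{\bar\omega^\kappa}{\omega_\infty^\kappa}.
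\end{equation}

Let $\varphi_+=(1+B\epsilon)\varphi_\infty+a\epsilon\ell+f$. We have $\bar\varphi\le\varphi_+$ at $t=0$ and on $\{\ell=\Lambda\}$, again because $C_1$ is large and $a\Lambda\ge Q$. Suppose that $\bar\varphi-\varphi_+$ has a positive maximum on $\{\ell\le\Lambda\}\times[0,t_1]$. At that point $\ddb\bar\varphi\le\ddb\varphi_+$. Since $a\Theta\ge T+kK\omega_{WP}$, it follows that $\bar\omega\le(1+B\epsilon)\omega_\infty$ there. By (\ref{subsol}),
$$\partial_t\bar\varphi+\bar\varphi\le\varphi_\infty+\kappa B\epsilon\le\dot\varphi_++\varphi_+,$$
which is a contradiction. So $\bar\varphi\le\varphi_+$. The function $e^t\varphi-\rho$ is $\omega_y$-plurisubharmonic on $M_y$, so $\varphi\le\bar\varphi+2K\epsilon$. Hence (\ref{lowerbar}) also holds with $\varphi$ and $\varphi_\infty$ exchanged. On $G=\{\ell\le\Lambda/4\}\subset M$ we conclude that
\begin{equation}\label{good}
e^t|\varphi-\varphi_\infty|\le S:=\frac Q4+\frac{CQ}{C_2}+CK\Lambda.
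\end{equation}

\medskip\noindent{\it Step 3: the complement of $G$.} By Lemma \ref{weight} and Ko\l odziej's theorem \cite{Ko}, there is a continuous $\omega_0$-plurisubharmonic function $v$ with $(\omega_0+\ddb v)^n=ce^{\gamma\ell}\Omega$. Put $\phi=(1-\epsilon)\varphi_\infty+\epsilon v$, which is $\hat\omega_t$-plurisubharmonic. Since $\omega(t)^n\le C\Omega$, for large $C_2$ we have
$$(\hat\omega_t+\ddb\phi)^n\ge c\,\epsilon^ne^{\gamma\Lambda/4}\Omega\ge2\,\omega(t)^n\quad\mbox{on }M\backslash G.$$
The open set $U=\{\varphi<\phi-\max_G(\phi-\varphi)\}$ lies in $M\backslash G$. The comparison principle gives $\int_U(\hat\omega_t+\ddb\phi)^n\le\int_U\omega(t)^n$, so $U$ is empty. Thus $\varphi\ge\varphi_\infty-(S+C)\epsilon$ on $M$.

Let $\alpha\le1$ be a H\"older exponent of $\varphi_\infty$. Apply the sub-mean value inequality to $\varphi$ on a coordinate ball of radius $r=ce^{-t_1/\alpha}$ about any $x\in M$. Since $\vol_{\omega_0}(M\backslash G)\le Ce^{-\gamma\Lambda/2}$, we obtain from (\ref{good})
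$$\varphi(x)\le\varphi_\infty(x)+S\epsilon+Cr^\alpha+Cr^{-2n}e^{-\gamma\Lambda/2}\le\varphi_\infty(x)+(S+C)\epsilon$$
for large $C_2$.

We have shown that $Q\le S+C$. Fixing $C_2$ large, we get $Q\le CK\Lambda\le C(1+t_1)^N$.
\end{proof}

\begin{coro}\label{crude}
For all $t\ge0$,
$$e^{-C(1+t)^N}\omega_0\le\omega(t)\le e^{C(1+t)^N}\omega_0.$$
\end{coro}
\begin{proof}
Let $\Box=\partial_t-\tr_\omega\ddb$. The parabolic Schwarz lemma gives
$$\Box\log\tr_\omega\omega_0\le C_0\tr_\omega\omega_0+1.$$
The function $\psi=e^t\varphi-(e^t-1)\varphi_\infty$ satisfies $|\psi|\le C(1+t)^N$ by Theorem \ref{potential}. On $M'$ it also satisfies
$$\Box\psi=e^t(u-\varphi_\infty-n)+\tr_\omega\omega_0+(e^t-1)\tr_\omega\omega_\infty\ge\tr_\omega\omega_0-Ce^t.$$
For small $\varsigma>0$ we have $\Box(-\varsigma\ell)\le\varsigma A\tr_\omega\chi\le\tr_\omega\omega_0$. The function
$$\log\tr_\omega\omega_0-(C_0+2)\psi-\varsigma\ell$$
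attains its maximum on $M'\times[0,t_1]$. At that point either $t=0$ or $\tr_\omega\omega_0\le Ce^t$. Letting $\varsigma\to0$ gives the lower bound. The upper bound then follows from $\omega(t)^n\le C\omega_0^n$.
\end{proof}

\subsection{Convergence of the distance functions}

\begin{prop}\label{cauchy}
For all large $t$ and all $t',t''\in[t,t+1]$,
$$d_{t''}\le d_{t'}+Ct^{3N/2}e^{-t/2}\quad\mbox{on }M\times M.$$
\end{prop}
\begin{proof}
Let $D_0=1+\sup_s\diam(M,d_s)$, and set
$$\tau_0=e^{-C_3t^N},\qquad\Lambda=C_4t^N,\qquad\eta=4\Lambda e^{-t},\qquad\tau_1=D_0\sqrt\eta.$$
Here $C_3$ is large, and $C_4$ is large in terms of $C_3$. We apply Section 2 to the Ricci flow with K\"ahler forms
$$\omega_\tau=(1-2\tau)\,\omega(s),\qquad s=t'+\log(1-2\tau),\qquad0\le\tau\le4\tau_1.$$
For large $t$ we have $s\in[t-1,t+1]$.

By Corollary \ref{crude}, these metrics satisfy Nash's inequality with constant $e^{Ct^N}$. Their scalar curvature is bounded. Nash's argument \cite{Na}, applied to the heat equation and to its conjugate, therefore gives
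\begin{equation}\label{kernel}
d\nu_{z,\tau}\le e^{Ct^N}\tau^{-n}\,\omega_0^n.
\end{equation}
Here and below, $\omega_0$ is the initial metric of (\ref{KRF}).

Fix $x\in M$ and let $h=d_{t''}(x,\cdot)$. We shall apply Theorem \ref{key} to a multiple of the fiber average
$$\bar h=V_F^{-1}\int_{M_y}h\,\omega_0^k,$$
with $E=M\backslash\{\ell<\Lambda\}$. Note that $\vol_{\omega_0}(E)\le Ce^{-2\gamma\Lambda}$.

\medskip\noindent{\it Hypothesis {\rm(a)}.} Transport by $\omega_0$-horizontal lifts preserves the volume forms $\omega_0^k$ of the fibers, because $\omega_0$ is closed. So $\bar h$ is locally Lipschitz on $Y'$. By Cauchy-Schwarz and (\ref{push}),
$$d\bar h(\xi)^2\le V_F^{-1}\int_{M_y}\omega(t'')[\xi^{\omega_0}]\,\omega_0^k\le\tilde\omega[\xi],\qquad\tilde\omega:=V_F^{-1}\pi_*\big(\omega(t'')\wedge\omega_0^k\big).$$
Let $\tilde\varphi$ be the fiber average of $\varphi(t'')$ with respect to $\omega_0^k$, and let $\lambda=(1+Ae^{-t})/(1-e^{1-t})$. By Lemma \ref{weight},
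$$0\le\tilde\omega=(1-e^{-t''})\chi+e^{-t''}T+\ddb\tilde\varphi\le\lambda\omega(s)+\ddb\psi_0$$
on $M'$, where $\psi_0=\tilde\varphi-e^{-t''}\ell-\lambda\varphi(s)$. Theorem \ref{potential} gives $|\psi_0+e^{-t''}\ell|\le\Lambda e^{-t}$ if $C_4$ is large.

Choose a smooth convex nondecreasing function $\Xi$ which equals the identity on $[-2,\infty)$ and is constant on $(-\infty,-4]$. Put
$$\psi_1=\Lambda e^{-t}\,\Xi\big(e^t\psi_0/\Lambda\big).$$
This function is constant near $M\backslash M'$, so it is smooth on $M$. It satisfies $|\psi_1|\le\eta$, and it equals $\psi_0$ on $M\backslash E$. Since $0\le\Xi'\le1$ and $\Xi''\ge0$,
\begin{equation}\label{trunc}
\lambda\omega(s)+\ddb\psi_1\ge0\ \mbox{ on }M,\qquad\lambda\omega(s)+\ddb\psi_1\ge\tilde\omega\ \mbox{ on }M\backslash E.
\end{equation}
Multiplying by $(1-2\tau)/\lambda$, we see that (a) holds for $\beta\bar h$, where $\beta^2=(1-4\tau_1)/\lambda$. Note that $0\le1-\beta\le C\sqrt\eta$.

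\medskip\noindent{\it Hypothesis {\rm(b)}.} The construction of (\ref{trunc}) works for every larger $\Lambda$. Integrating against $\omega_0^{n-1}$ and letting $\Lambda\to\infty$ gives $\int_{M'}\tilde\omega\wedge\omega_0^{n-1}\le C$. The function $\bar h$ is bounded, and proper analytic subsets have zero capacity. Hence $\bar h\in W^{1,2}(M)$ and $\int|d\bar h|^2_{\omega_0}\omega_0^n\le C$. By (\ref{kernel}), Corollary \ref{crude} and H\"older's inequality, for $\tau\ge\tau_0$,
\begin{equation}\label{bad}
\int_E\big(1+|d\bar h|^{4/3}\big)d\nu_{z,\tau}\le e^{Ct^N}\tau_0^{-n}e^{-2\gamma\Lambda/3}\le e^{-t}
\end{equation}
if $C_4$ is large. Since $(\eta/\tau_1)^{4/3}\ge ce^{-2t/3}$, this proves (b).

\medskip\noindent{\it Conclusion.} By Corollary \ref{crude}, $h$ is $e^{Ct^N}$-Lipschitz for $\omega_0$ and for every $\omega_\tau$. If $k\ge1$, apply Lemma \ref{osc} on the fibers with $\ell\le\Lambda$, taking $\sigma=\omega(t'')|_{M_y}$, $a^2=V_Fe^{-t''}$ and $r=e^{-C\Lambda}$. We may assume that $h$ varies by at most $e^{-t}$ on each $D(x',r)$. It follows that
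$$|h-\bar h|\le Ct^Ne^{-t/2}\quad\mbox{on }M\backslash E.$$
If $k=0$, then $h=\bar h$ on $M'$. In both cases $|h-\bar h|\le D_0$ on $M'$.

Let $H$ be the function (\ref{defH}) associated with $\bar h$. The last two bounds, together with (\ref{bad}) and (\ref{endpoint}) for $h$, give
$$|H(z,\tau_0)-h(z)|\le Ct^Ne^{-t/2}+D_0e^{-t}+e^{Ct^N}\sqrt{\tau_0}\le Ct^Ne^{-t/2}$$
for all $z\in M$, if $C_3$ is large. Now (\ref{dist}) yields
$$d_{t''}(x,x')=h(x')-h(x)\le\beta^{-1}\big(d_{t'}(x,x')+C\sqrt\eta\,t^N\big)+Ct^Ne^{-t/2}.$$
Since $\sqrt\eta\le Ct^{N/2}e^{-t/2}$, the proposition follows.
\end{proof}

\begin{proof}[Proof of {\rm(\ref{upper})}]
Proposition \ref{cauchy} is symmetric in $t'$ and $t''$. Summing it over unit time intervals, we see that $d_t$ converges uniformly to a continuous pseudo-distance $d$ on $M$, and that
$$|d_t-d|\le C(1+t)^{3N/2}e^{-t/2}.$$

Let $x,x'\in M^\circ$. Any smooth path in $Y^\circ$ from $\pi(x)$ to $\pi(x')$ lifts to a path from $x$ to $x'$, up to a piece inside a fiber. By Theorem \ref{known} (3), the $\omega(t)$-length of the lift tends to the $\omega_\infty$-length of the original path. So $d\le\pi^*d_\infty$ on $M^\circ$, and by continuity on $M$.

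This gives a surjective $1$-Lipschitz map from $(Y,d_\infty)$ onto the metric space defined by $d$. The latter is the Gromov-Hausdorff limit of $(M,d_t)$, so it is isometric to $(Y,d_\infty)$ by Theorem \ref{known} (4). A surjective $1$-Lipschitz self-map of a compact metric space is an isometry \cite[Theorem 1.6.15]{BBI}. Hence $d=\pi^*d_\infty$.
\end{proof}

\subsection{Lower bound for the rate}

The two propositions below complete the proof of Theorem \ref{main}.

\begin{prop}\label{low1}
If $\kappa<n$, then $d_{GH}\big((M,d_t),(Y,d_\infty)\big)\ge ce^{-t/2}$ for large $t$, and
\begin{equation}\label{liminf}
\liminf_{t\to\infty}e^{t/2}\delta(t)\ge\sup_{y\in Y^\circ}\diam(M_y,\omega_y).
\end{equation}
\end{prop}
\begin{proof}
The case $\kappa=0$ follows from \cite{Cao}. Otherwise, trivialize $\pi$ smoothly near $y\in Y^\circ$ and dilate the base coordinates by $e^{t/2}$. By Theorem \ref{known} (3), the metrics $e^t\omega(t)$ converge in $C^0_{loc}$ to the product $\mathbb C^\kappa\times(M_y,\omega_y)$. So $e^{t/2}d_t\to d_{\omega_y}$ on $M_y\times M_y$, which gives (\ref{liminf}).

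Suppose that $e^{t/2}d_{GH}\to0$ along a sequence. Then this $2n$-dimensional product is a pointed limit of rescalings of $Y$. By Bishop-Gromov comparison on $Y$, any such limit has Hausdorff dimension at most $2\kappa<2n$. This is a contradiction.
\end{proof}

On an elliptic surface with nonconstant $j$-invariant, the flat fibers have fixed area and unbounded diameter. So (\ref{liminf}) gives the example mentioned in the introduction.

\begin{prop}\label{low2}
If $\kappa=n$ and $K_M$ is not ample, then $\delta(t)\ge ce^{-t/2}$ for large $t$.
\end{prop}
\begin{proof}
Here $n\ge2$, and $\omega(t)^n\le C\omega_\infty^n$ by Theorem \ref{known}. Give $\mathcal O_Y(1)$ the continuous Hermitian metric with curvature $m\omega_\infty$. For $j\ge1$ let $\{s_i\}$ be an orthonormal basis of $H^0(Y,\mathcal O(j))$ for the norm $\|s\|^2=\int|s|^2(j\omega_\infty)^n$. We use three further known facts.
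\begin{itemize}
\item[(i)] There is $j_0$ such that $C^{-1}\le\sum|s_i|^2\le C$ whenever $j_0$ divides $j$ \cite[Theorem 3.2]{LTZ}.
\item[(ii)] On $Y^\circ$, $|\nabla s|_{\omega_\infty}\le C\sqrt j\,\|s\|$ for all $s\in H^0(Y,\mathcal O(j))$ \cite[Proposition 7]{Sz}; see also \cite[Section 2]{ZZ}.
\item[(iii)] The metrics $\omega(t)$ satisfy $\|\phi\|_{L^{2n/(n-1)}}\le C\|\phi\|_{W^{1,2}}$ uniformly in $t$ \cite[Theorem 1.2]{ZZ}.
\end{itemize}
By (i) and (ii), for $j$ divisible by $j_0$ the projective embedding $\Phi=[s_i]$ of $(Y,d_\infty)$ is $C\sqrt j$-Lipschitz. We also regard $\Phi$ as a map on $M$.

We have $\delta(t)>0$, since $\pi$ is not injective, and $\delta(t)\to0$. Fix a small constant $c_0$, and let $j$ be the largest multiple of $j_0$ with $r:=c_0/\sqrt j\ge\delta(t)$. It suffices to prove that $j\le Ce^t$.

We first claim that
\begin{equation}\label{schwarz}
\Phi^*\omega_{FS}\le Cj\,\omega(t).
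\end{equation}
Fix $x\in M$. The map $\pi$ sends $B_{d_t}(x,r)$ into $B_{d_\infty}(\pi(x),2r)$. So $B_{d_t}(x,r)$ has volume at most $Cr^{2n}$, by Theorem \ref{known} (4). If $c_0$ is small, $\Phi$ maps this ball into the unit ball of the affine chart centered at $\Phi(x)$. It is therefore enough to show that $|\partial f|^2(x)\le Cr^{-2}$ for every holomorphic function $f$ on $B_{d_t}(x,r)$ with $|f|\le1$.

Let $G=|\partial f|^2$. The Bochner formula, in complex notation, reads
$$\tr_\omega\ddb G=|\nabla\partial f|^2-(\chi+\ddb u)(\nabla f,\overline{\nabla f}).$$
Multiply by $\zeta^2G^{q-1}$, where $q\ge1$ and $\zeta$ is a cutoff function, and integrate the term with $\ddb u$ by parts once. Using Theorem \ref{known} (1) and $|\nabla G|\le CG^{1/2}|\nabla\partial f|$, we get
$$\int\zeta^2G^{q-1}|\nabla\partial f|^2\le Cq^2\int\big(\zeta^2+|\nabla\zeta|^2\big)G^q.$$
Hence
$$\int|\nabla(\zeta G^{q/2})|^2\le Cq^4\int\big(\zeta^2+|\nabla\zeta|^2\big)G^q.$$
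Moser iteration with (iii), followed by the Caccioppoli inequality for the harmonic function $f$, gives
$$G(x)\le Cr^{-2n}\int_{B_{d_t}(x,r/2)}G\le Cr^{-2}.$$
This proves (\ref{schwarz}).

Since $K_M$ is not ample, some fiber $\pi^{-1}(y_0)$ has dimension $l\ge1$. Let $\Sigma$ be a component of that dimension. Choose the basis so that $s_i(y_0)=0$ for $i\ge1$, and put $z=(s_i/s_0)_{i\ge1}$ and $U=\{|z|<1\}\subset M$. By (i), $|s_0|^2\ge c$ on $U$. As $\|s_0\|=1$, we get $\int_U\omega(t)^n\le Cj^{-n}$.

The zero set of $z$ is $\pi^{-1}(y_0)$. King's formula \cite[Chapter III]{De} gives
$$\Big(\frac1{2\pi}\ddb\log|z|^2\Big)^{n-l}\ge[\Sigma].$$
By Stokes' theorem and (\ref{schwarz}),
$$e^{-lt}\int_\Sigma\omega_0^l=\int_\Sigma\omega(t)^l\le C\int_U\big(\ddb|z|^2\big)^{n-l}\wedge\omega(t)^l\le Cj^{n-l}\int_U\omega(t)^n\le Cj^{-l}.$$
Thus $j\le Ce^t$.
\end{proof}

We close with the gap that remains. When $K_M$ is not ample, Theorem \ref{main} gives
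$$\lim_{t\to\infty}\frac{\log\delta(t)}t=-\frac12,$$
but the upper and lower bounds differ by a power of $t$. For $\kappa=n$, a factor $t^{1/2}$ comes from Theorem \ref{potential} and a factor $t$ from the logarithm in (\ref{dist}). We do not know whether $\delta(t)=O(e^{-t/2})$ in that case.

\begin{thebibliography}{99}

\bibitem{BL} D. Bakry and M. Ledoux, {\it A logarithmic Sobolev form of the Li-Yau parabolic inequality}, Rev. Mat. Iberoam., 22 (2006), 683-702.

\bibitem{Ba} R. H. Bamler, {\it Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093

\bibitem{BM} S. Bando and T. Mabuchi, {\it Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math., 10 (1987), 11-40.

\bibitem{BCS} M. Braun, Y.-J. Choi and G. Schumacher, {\it K\"ahler forms for families of Calabi-Yau manifolds}, arXiv:1702.07886

\bibitem{BBI} D. Burago, Y. Burago and S. Ivanov, A course in metric geometry, Amer. Math. Soc., 2001.

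\bibitem{Cao} H.D. Cao, {\it Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds}, Invent. Math., 81 (1985), 359-372.

\bibitem{De} J.-P. Demailly, Complex analytic and differential geometry, online book.

\bibitem{FL} F. T.-H. Fong and J. Liu, {\it Gromov-Hausdorff convergence of constant scalar curvature K\"ahler metrics near the canonical class}, arXiv:2610.21934

\bibitem{FZ} F. T.-H. Fong and Z. Zhang, {\it The collapsing rate of the K\"ahler-Ricci flow with regular infinite time singularity}, arXiv:1202.3199

\bibitem{GSS} B. Guo, J. Song and J. Sturm, {\it Geometric stability for complex Monge-Amp\`ere equations}, arXiv:2609.28978

\bibitem{GSW} B. Guo, J. Song and B. Weinkove, {\it Geometric convergence of the K\"ahler-Ricci flow on complex surfaces of general type}, arXiv:1505.00705

\bibitem{Ko} S. Ko\l odziej, {\it The complex Monge-Amp\`ere equation}, Acta Math., 180 (1998), 69-117.

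\bibitem{Ku} K. Kuwada, {\it Space-time Wasserstein controls and Bakry-Ledoux type gradient estimates}, Calc. Var. PDE, 54 (2015), 127-161.

\bibitem{LTZ} M.-C. Lee, V. Tosatti and J. Zhang, {\it Gromov-Hausdorff limits of immortal K\"ahler-Ricci flows}, arXiv:2602.19913

\bibitem{Li17} Y. Li, {\it On collapsing Calabi-Yau fibrations}, arXiv:1706.10250

\bibitem{Li24} Y. Li, {\it Uniform Skoda integrability and Calabi-Yau degeneration}, Anal. PDE, 17 (2024).

\bibitem{LT20} Y. Li and V. Tosatti, {\it Diameter bounds for degenerating Calabi-Yau metrics}, arXiv:2006.13068

\bibitem{LT21} Y. Li and V. Tosatti, {\it On the collapsing of Calabi-Yau manifolds and K\"ahler-Ricci flows}, arXiv:2107.00836

\bibitem{MS} J. H. Michael and L. M. Simon, {\it Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$}, Comm. Pure Appl. Math., 26 (1973), 361-379.

\bibitem{Na} J. Nash, {\it Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math., 80 (1958), 931-954.

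\bibitem{Pe} G. Perelman, {\it The entropy formula for the Ricci flow and its geometric applications}, arXiv:math.DG/0211159

\bibitem{Sch} G. Schumacher, {\it Positivity of relative canonical bundles and applications}, Invent. Math., 190 (2012), 1-56.

\bibitem{So} J. Song, {\it Riemannian geometry of K\"ahler-Einstein currents}, arXiv:1404.0445

\bibitem{ST12} J. Song and G. Tian, {\it Canonical measures and K\"ahler-Ricci flow}, J. Amer. Math. Soc., 25 (2012), 303-353.

\bibitem{ST16} J. Song and G. Tian, {\it Bounding scalar curvature for global solutions of the K\"ahler-Ricci flow}, Amer. J. Math., 138 (2016), 683-695.

\bibitem{STZ} J. Song, G. Tian and Z.L. Zhang, {\it Collapsing behavior of Ricci-flat K\"ahler metrics and long time solutions of the K\"ahler-Ricci flow}, arXiv:1904.08345

\bibitem{Sz} G. Sz\'ekelyhidi, {\it Gromov-Hausdorff limits of collapsing Calabi-Yau fibrations}, preprint, 2025.

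\bibitem{TZ06} G. Tian and Z. Zhang, {\it On the K\"ahler-Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B, 27 (2006), 179-192.

\bibitem{TZ15} G. Tian and Z.L. Zhang, {\it Convergence of K\"ahler-Ricci flow on lower dimensional algebraic manifolds of general type}, Int. Math. Res. Not., 2016.

\bibitem{TWY} V. Tosatti, B. Weinkove and X. Yang, {\it The K\"ahler-Ricci flow, Ricci-flat metrics and collapsing limits}, Amer. J. Math., 140 (2018), 653-698.

\bibitem{Ts} H. Tsuji, {\it Existence and degeneration of K\"ahler-Einstein metrics on minimal algebraic varieties of general type}, Math. Ann., 281 (1988), 123-133.

\bibitem{Wa} B. Wang, {\it The local entropy along Ricci flow. Part A: the no-local-collapsing theorems}, Camb. J. Math., 6 (2018), 267-346.

\bibitem{ZZ} L. Zhang and Z.L. Zhang, {\it Convergence of scalar curvature of long time K\"ahler-Ricci flow on K\"ahler manifold}, arXiv:2606.17402

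\end{thebibliography}

\end{document}
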